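\documentclass[a4paper,12pt]{amsart}
\usepackage{times,fullpage,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem*{claim}{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb P}
\newcommand{\V}{\mathbb V}
\newcommand{\D}{\mathbb D}
\newcommand{\OO}{\mathcal O}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\nrd}{\operatorname{nrd}}
\newcommand{\trd}{\operatorname{trd}}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}

\title{The convex hull of the Hodge diamonds of three-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all universal linear inequalities among the Hodge numbers of smooth complex projective three-folds.
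Apart from the Lefschetz conditions there are exactly three generators, and the closed convex hull of all Hodge diamonds is a polyhedral cone with seven extremal rays.
One of these rays is attained by three-folds with $h^{1,1}=4$, $h^{2,1}=3$ and arbitrarily large $h^{2,0}=h^{3,0}$.
In every dimension, we also realize all truncated Hodge diamonds with $h^{1,0}=0$ whose primitive diagonal entries exceed a bound which depends only on the dimension.
\end{abstract}

\maketitle

\section{Introduction}
The Hodge numbers of a smooth complex projective variety of dimension $n$ satisfy $h^{0,0}=1$ and $h^{i,j}=h^{j,i}=h^{n-i,n-j}$.
They also satisfy the Lefschetz conditions, which say that the primitive Hodge numbers are nonnegative:
\begin{equation}\label{eq:Lef}
l^{i,j}:=h^{i,j}-h^{i-1,j-1}\geq 0\quad\text{for } i+j\leq n .
\end{equation}
A collection of natural numbers with these properties is called a formal Hodge diamond.
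The construction problem, surveyed by Simpson \cite{Si}, is to decide which formal Hodge diamonds come from varieties.

Paulsen and Schreieder \cite{PS} proved that Hodge numbers satisfy no further polynomial equations and no further congruences.
They do satisfy further inequalities: for surfaces, the Bogomolov--Miyaoka--Yau inequality implies
\begin{equation}\label{eq:surf}
h^{2,0}\leq h^{1,1}-1 ,
\end{equation}
see \cite[Proposition 22]{Sch}.
To find all universal inequalities in a given dimension is a problem from \cite{Si} which is left open in \cite[Section 10]{Sch}.
Schreieder shows there that a nontrivial linear inequality has to involve both the horizontal and the vertical middle axis of the diamond.

Our main result solves this problem for linear inequalities in dimension three.
It is stated in the first subsection below.
The second describes the new examples behind it, and the third contains a construction theorem in arbitrary dimension.

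\subsection{Universal linear inequalities in dimension three}
The Hodge diamond of a three-fold $X$ is determined by the vector of primitive Hodge numbers
\[
l(X)=(q,a,p,u,v):=\bigl(h^{1,0},\ h^{2,0},\ h^{3,0},\ h^{1,1}-1,\ h^{2,1}-h^{1,0}\bigr)\in\R^5 .
\]
In these coordinates, (\ref{eq:Lef}) defines the nonnegative orthant and $l(\CP^3)=0$.

\begin{theorem}\label{thm:main}
Every smooth complex projective three-fold satisfies
\begin{align}
h^{2,0}&\leq h^{1,1}-1+h^{3,0}+h^{1,0}, \label{eq:I}\\
h^{2,0}&\leq h^{1,1}-1+\tfrac43\, h^{3,0}, \label{eq:II}\\
h^{2,0}&\leq h^{1,1}-1+h^{3,0}+\tfrac12\,(h^{2,1}-h^{1,0}). \label{eq:III}
\end{align}
Conversely, every linear inequality, with or without constant term, which holds for the Hodge numbers of all such three-folds is a consequence of (\ref{eq:Lef}) and (\ref{eq:I})--(\ref{eq:III}).

The closed convex hull of the vectors $l(X)$ is the cone defined by these inequalities.
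Its extremal rays are spanned by the coordinate vectors $e_q,e_p,e_u,e_v$ and by
\[
e_a+e_u,\qquad e_a+e_p,\qquad (1,4,3,0,2).
\]
\end{theorem}

None of the three inequalities can be omitted.
Since compact K\"ahler three-folds deform to projective ones \cite{Lin}, the theorem also holds in the K\"ahler category.

The published inequalities for three-folds that we know of need extra hypotheses.
Those of Lazarsfeld--Popa \cite{LP} and Lombardi \cite{Lo} concern irregular manifolds with conditions on their fibrations or one-forms, and those of \cite[Appendix A]{Sch} assume $h^{1,1}=1$ or that the canonical bundle is ample.
The work closest to our proof of (\ref{eq:I}) is that of Cascini--Zhang \cite{CZ} and Cascini--Tasin \cite{CT}, who bound the singularities and the volume of a minimal model by the topology of a smooth model.

\subsection{Inner Hodge numbers do not bound outer ones}
To prove that a list of inequalities is complete, one has to construct varieties along every extremal ray.
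Five of the seven rays are attained by known varieties.
The remaining two are provided by the next result.

\begin{theorem}\label{thm:examples}
For every $d\geq1$ there are smooth complex projective three-folds whose Hodge numbers $(h^{1,0},h^{2,0},h^{3,0},h^{1,1},h^{2,1})$ are
\begin{enumerate}
\item $(1,\ 12d,\ 12d,\ 4,\ 3)$;\label{item:six}
\item $(1,\ 0,\ 4d,\ 20,\ 19)$.\label{item:K3}
\end{enumerate}
\end{theorem}

It was suggested in \cite{Si} that the outer Hodge numbers might be dominated by the inner ones.
By \cite[Theorem 5]{Sch}, a single Hodge number never dominates another one nontrivially outside of dimension two.
Theorem \ref{thm:examples} shows that for three-folds, no function of all inner Hodge numbers together bounds $h^{2,0}$ or $h^{3,0}$.
Theorem \ref{thm:main} classifies the dominations by arbitrary sets of Hodge numbers.

\begin{corollary}\label{cor:dom}
Let $h$ be one of $h^{1,0},h^{2,0},h^{3,0},h^{1,1},h^{2,1}$, and let $\Sigma$ be a subset of the other four.
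Then $h$ is bounded from above on all smooth projective three-folds by an affine linear function of the members of $\Sigma$ if and only if either $h=h^{1,0}$ and $h^{2,1}\in\Sigma$, or $h=h^{2,0}$ and $h^{1,1},h^{3,0}\in\Sigma$.
\end{corollary}

\subsection{The truncated Hodge diamond of regular varieties}
A truncated formal Hodge diamond is obtained by deleting the row $i+j=n$.
In \cite[Theorem 3]{Sch}, such a diamond is realized under two assumptions.
The $l^{i,i}$ have to exceed a constant, and at most one of $h^{1,0},\dots,h^{n-1,0}$, or else only the last two, may be nonzero.
For $h^{1,0}=0$ we remove the second assumption, at the price of a larger constant in the first.

\begin{theorem}\label{thm:trunc}
Let $n\geq3$.
A truncated $n$-dimensional formal Hodge diamond with $h^{1,0}=0$ and
\[
l^{i,i}\geq \binom{2n-4}{i}+\frac{i(n-1)^2}{4}\qquad\text{for } 1\leq i<n/2
\]
is realized by an $n$-dimensional smooth complex projective variety.
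\end{theorem}

Thus, for regular varieties, the Hodge numbers off the two middle axes satisfy no constraint of any kind beyond the symmetries and (\ref{eq:Lef}).
The hypothesis on $h^{1,0}$ cannot be dropped, see Remark \ref{rem:q}.
We do not determine the linear inequalities for the full diamond in dimension four or higher.

\subsection{Organization of the paper}
Section \ref{sec:outline} explains the ideas, and Section \ref{sec:fib} collects facts about three-folds fibred over curves.
The inequalities are proved in Section \ref{sec:uniruled} for uniruled three-folds and in Section \ref{sec:minimal} for all others.
Section \ref{sec:examples} contains the extremal examples, including those of Theorem \ref{thm:examples}.
Theorem \ref{thm:main} and Corollary \ref{cor:dom} are deduced in Section \ref{sec:main}.
Theorem \ref{thm:trunc} is proved in Section \ref{sec:trunc}.

\subsection{Notation and conventions}
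We work over $\C$.
Three-folds, surfaces and curves are smooth, projective and connected unless stated otherwise.
A fibration is a surjective morphism with connected fibres.
We write $e(X)$ for the topological Euler number and $\rho(X)$ for the Picard number.
The letters $q,a,p,u,v$ denote the coordinates of $l(X)$, so that (\ref{eq:I})--(\ref{eq:III}) together read
\begin{equation}\label{eq:min}
a\leq u+p+\min\left(q,\ p/3,\ v/2\right).
\end{equation}

\section{Outline of the methods}\label{sec:outline}
If $X$ is uniruled, its two-forms come from a minimal surface $S$.
The map $X\dashrightarrow S$ is only rational, but we show that it still embeds $H^2(S)$ into $H^2(X)$, and so (\ref{eq:surf}) applies.
If $X$ is not uniruled, then $\chi(\OO_X)$ can be positive only because of the singularities of a minimal model, and these are bounded by $\rho(X)$.
This gives (\ref{eq:I}).
In fact $a\leq u+p$ holds unless the Albanese map fibres $X$ over a curve of genus at least two, with fibres $F$ such that $\chi(\OO_F)=0$ and $h^{1,0}(F)\geq2$.
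In that case, the variations of Hodge structure on $H^1(F)$ and $H^2(F)$ give (\ref{eq:II}) and (\ref{eq:III}) respectively.

Both families in Theorem \ref{thm:examples} are obtained from a single fibration over an elliptic curve by \'etale base change.
Constant local systems then make a bounded contribution to cohomology.
The nonconstant local systems will be symmetric powers of the standard one on a modular or Shimura curve, and these contribute only outer classes, as in the Eichler--Shimura isomorphism.
The difficulty is that the total space must be smooth and projective with \emph{all fibres irreducible}, since otherwise $h^{1,1}$ grows with the degree of the base change.

For elliptic surfaces this is ruled out by (\ref{eq:surf}).
For instance, the universal elliptic curve over the genus one curve $X(6)$ has hexagons as singular fibres, and its fibre square has fibres with $36$ components.
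The key observation is that one group of translations of the fibre square permutes these $36$ components simply transitively at all cusps at once.
For the second family we use K3 surfaces over a Shimura curve of genus one.
It has no cusps, and each of its elliptic points gives a fibre with one node.

\section{Three-folds fibred over curves}\label{sec:fib}
Let $f:X\to C$ be a fibration of a three-fold over a curve of genus $g$, with general fibre $F$.
Let $j:C^\circ\hookrightarrow C$ be the set of regular values, let $\V^i:=R^if_*\Q|_{C^\circ}$, and let $n_t$ be the number of irreducible components of $f^{-1}(t)$.

By the decomposition theorem \cite{BBD}, $Rf_*\Q$ is the sum of the $j_*\V^i[-i]$ and of shifted skyscraper sheaves.
The skyscrapers in degrees two and four are dual, and the one in degree four has rank $n_t-1$ at $t$.
Hence
\begin{equation}\label{eq:b2}
b_2(X)=1+h^1(C,j_*\V^1)+h^0(C^\circ,\V^2)+\sum_{t\in C}(n_t-1).
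\end{equation}
If $c_t$ is the codimension of the local monodromy invariants of $\V^1$ at $t$, then the Euler characteristic of $j_*\V^1$ gives
\begin{equation}\label{eq:h1}
h^1(C,j_*\V^1)=(2g-2)\,b_1(F)+\sum_{t}c_t+2h^0(C^\circ,\V^1).
\end{equation}
In our examples, all Hodge numbers will be computed from these formulas together with
\begin{align}
h^{i,0}(X)&=h^0(C,R^if_*\OO_X)+h^1(C,R^{i-1}f_*\OO_X),\label{eq:Leray}\\
e(X)&=2-4h^{1,0}+2b_2-2h^{3,0}-2h^{2,1}.\label{eq:euler}
\end{align}

\begin{lemma}\label{lem:higgs}
If $g\geq1$, then $h^{2,1}(X)\geq (g-1)\bigl(h^{1,1}(F)-h^{2,0}(F)\bigr)+1$.
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the image of $R^1f_*\Omega^1_X$ in $j_*\bigl(R^1f_*\Omega^1_{X/C}|_{C^\circ}\bigr)$.
It is coherent and torsion free, hence a vector bundle.
Over $C^\circ$, the relative cotangent sequence identifies it with the kernel of the Kodaira--Spencer map
\[
R^1f_*\Omega^1_{X/C}\longrightarrow R^2f_*\OO_X\otimes\omega_C .
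\]
So $\rk\mathcal K\geq h^{1,1}(F)-h^{2,0}(F)$.

Choose a finite cover $\nu:C'\to C$ and a semistable reduction $f':X'\to C'$, with a morphism $X'\to X\times_CC'$ which is an isomorphism over the generic point of $C'$.
Pull-back of forms maps $\nu^*R^1f_*\Omega^1_X$ to the locally free Hodge bundle $R^1f'_*\Omega^1_{X'/C'}(\log)$.
Looking at the generic point, we see that this map factors through an embedding of $\nu^*\mathcal K$ into the kernel of the logarithmic Kodaira--Spencer map.
Subsheaves of this kernel have nonpositive degree, see \cite{Zuo} or \cite[Lemma 1.2]{VZ}.
Thus $\deg\mathcal K\leq0$.

A K\"ahler class on $X$ gives a nonzero section of $\mathcal K$, and Riemann--Roch yields $h^1(\mathcal K)\geq(g-1)\rk\mathcal K+1$.
Finally, since $C$ is a curve, $H^1(C,\mathcal K)$ is a quotient of $H^1(C,R^1f_*\Omega^1_X)$, which is a subspace of $H^2(X,\Omega^1_X)$.
\end{proof}

\section{Uniruled three-folds}\label{sec:uniruled}

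\begin{proposition}\label{prop:uniruled}
A uniruled three-fold $X$ satisfies $a\leq u$.
\end{proposition}

\begin{proof}
We may assume $a>0$.
All holomorphic forms on $X$ come from the base of its maximal rationally connected fibration.
This base is therefore birational to a minimal surface $S$ with $h^{2,0}(S)=a>0$.
Resolve $X\dashrightarrow S$ by a sequence of smooth blow-ups $\mu:\tilde X\to X$.
We obtain a fibration $f:\tilde X\to S$ with general fibre $\CP^1$.

\begin{claim}
Every prime divisor $B\subset S$ is dominated by a prime divisor on $\tilde X$ which is not $\mu$-exceptional.
\end{claim}

Let $A\subset S$ be a general very ample curve and let $b\in A\cap B$.
The scheme $f^{-1}(A)$ is a smooth surface, and $f^{-1}(A)\to A$ has a section by Tsen's theorem.
Let $x$ be the point of this section over $b$.
Then $f$ is a submersion at $x$.

Since $K_S$ is semiample, there is some $\sigma\in H^0(S,mK_S)$ with $m\geq1$ and $\sigma(b)\neq0$.
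By Hartogs' theorem, $f^*\sigma=\mu^*\sigma_X$ for a section $\sigma_X$ of $(\Omega^2_X)^{\otimes m}$.
As $f^*\sigma$ does not vanish at $x$, the section $\sigma_X$ does not vanish at $y:=\mu(x)$.
It is an $m$-th tensor power at general points, and hence at all points.
So near $y$ we have $\sigma_X=\alpha^{\otimes m}$ for a nowhere vanishing holomorphic two-form $\alpha$.
This form is closed, because on a dense open set it is locally pulled back from $S$.
By Darboux's theorem, $\alpha=\psi^*(dz_1\wedge dz_2)$ for a submersion $\psi$ from a neighbourhood of $y$ to $\C^2$.

Near $x$, the form $\mu^*\alpha$ is also the pull-back under $f$ of an $m$-th root of $\sigma$.
Hence $\psi\circ\mu$ and $f$ are submersions near $x$ whose differentials have the same kernels.
It follows that $f=\vartheta\circ\psi\circ\mu$ near $x$, for a biholomorphic germ $\vartheta$.
On a small connected neighbourhood of $y$, the maps $f\circ\mu^{-1}$ and $\vartheta\circ\psi$ thus agree on a nonempty open subset, and so they coincide.
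That is, $X\dashrightarrow S$ is defined and submersive at $y$, and sends $y$ to $b$.
A component through $y$ of the preimage of $B$ is a divisor on $X$ which dominates $B$.
This proves the claim.

Next we show that the morphism of Hodge structures $\mu_*f^*:H^2(S,\Q)\to H^2(X,\Q)$ is injective.
If $\eta$ lies in its kernel, then $f^*\eta$ is the class of a $\mu$-exceptional $\Q$-divisor $E$.
Intersecting with an ample divisor and pushing forward to $S$, we see that $\eta$ is a divisor class.
The components of $E$ are uniruled, so they do not dominate $S$.

For a general very ample curve $A\subset S$, the restriction of $E$ to $f^{-1}(A)$ is therefore supported in fibres over general points of prime divisors of $S$.
It has degree zero on every fibre component, so by Zariski's lemma it is a linear combination of full fibres.
By the claim, each of these fibres has a component which is not contained in the support of $E$.
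Hence $E|_{f^{-1}(A)}=0$ and $\eta\cdot A=0$.
As ample classes span the N\'eron--Severi group, $\eta=0$.

We conclude from (\ref{eq:surf}) that $u+1=h^{1,1}(X)\geq h^{1,1}(S)\geq a+1$.
\end{proof}

\section{Three-folds which are not uniruled}\label{sec:minimal}
\subsection{The holomorphic Euler characteristic}
Let $X$ be a three-fold which is not uniruled.
The minimal model program turns $X$ into a $\Q$-factorial terminal three-fold $Y$ with nef canonical class.
The singularities of $Y$ are isolated and rational.
We use the following results.
\begin{enumerate}
\item[(A)] If $r_1,r_2,\dots$ are the indices in the basket of singularities of $Y$, then by \cite[Section 10]{Reid}
\[
24\chi(\OO_X)=-K_Y\cdot c_2(Y)+\sum(r_i-1/r_i).
\]
\item[(B)] We have $\sum r_i\leq2\rho(X)$ by \cite[Proposition 3.3]{CZ}, which rests on \cite{CH}.
\item[(C)] Call a torsion free sheaf on $Y$ generically nef if each of its torsion free quotients $\mathcal Q$ satisfies $c_1(\mathcal Q)\cdot H\cdot H'\geq0$ for all ample $H,H'$.
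The reflexive cotangent sheaf $\Omega_Y^{[1]}$ is generically nef.
If $\mathcal E$ is generically nef and $c_1(\mathcal E)$ is nef, then $c_2(\mathcal E)\cdot H\geq0$ for all nef $H$.
Both statements are due to Miyaoka \cite[Section 6]{Miy}.
\end{enumerate}

\begin{proposition}\label{prop:chi}
If $X$ is not uniruled, then $\chi(\OO_X)\leq u/11$.
If moreover $X$ is fibred over a curve $C$ of genus $g\geq1$ with general fibre $F$, then
\[
\chi(\OO_X)+(g-1)\chi(\OO_F)\leq u/11 .
\]
\end{proposition}

\begin{proof}
By (A) and (B),
\[
\chi(\OO_X)+K_Y\cdot c_2(Y)/24\leq(u+1)/12 .
\]
An integer which is at most $(u+1)/12$ is at most $u/11$.
Since $K_Y\cdot c_2(Y)\geq0$ by (C), the first assertion follows.
For the second, it suffices to prove
\begin{equation}\label{eq:Kc2}
K_Y\cdot c_2(Y)\geq24(g-1)\chi(\OO_F).
\end{equation}

As $g\geq1$ and $Y$ has rational singularities, we get a fibration $f:Y\to C$.
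We may replace $F$ by the general fibre of $f$, which is smooth and birational to it.
The divisor $N:=K_Y-f^*K_C$ is nef.
Indeed, for divisible $m$, the sheaf $\OO_Y(mN)$ is a quotient of $f^*f_*\OO_Y(mN)$ by abundance \cite{Ka2}, and $f_*\OO_Y(mN)$ is nef by \cite{Ka1}.

The saturation of $f^*\omega_C$ in $\Omega^{[1]}_Y$ is $\OO_Y(f^*K_C+R)$, where $R$ is an effective divisor supported in fibres.
Let $\mathcal Q$ be the quotient of $\Omega^{[1]}_Y$ by this subsheaf, and put
\[
\mathcal E:=\OO_Y(R)\oplus\mathcal Q .
\]
Both summands are generically nef, and $c_1(\mathcal E)=N$.
On the smooth locus of $Y$ we have $c_2(Y)=c_2(\mathcal E)+f^*K_C\cdot c_1(\mathcal Q)$.
Both $c_1(\mathcal Q)$ and $N$ restrict to $K_F$ on $F$, so (C) gives
\[
N\cdot c_2(Y)\geq(2g-2)K_F^2 .
\]
Adding $f^*K_C\cdot c_2(Y)=(2g-2)c_2(F)$ and using Noether's formula, we obtain (\ref{eq:Kc2}).
\end{proof}

\subsection{The three inequalities}
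The next lemma is a variant of a classical estimate for surfaces, cf.\ \cite[Section IV.5]{BHPV}.

\begin{lemma}\label{lem:alb}
If the Albanese image of a three-fold $X$ has dimension at least two, then $u\geq2(q-1)$.
\end{lemma}

\begin{proof}
The one-forms pulled back along a fibration over a curve form a proper subspace of $H^{1,0}(X)$.
There are only countably many such subspaces, since each is determined by a rational Hodge substructure of $H^1(X,\Q)$.
Choose $\alpha\neq0$ outside all of them.
By the Castelnuovo--de Franchis theorem, $\alpha\wedge\beta=0$ implies $\beta\in\C\alpha$ for $\beta\in H^{1,0}(X)$.

Consider the $\R$-linear map
\[
H^{1,0}(X)\longrightarrow H^{1,1}(X,\R),\qquad \beta\longmapsto\sqrt{-1}\,(\alpha\wedge\bar\beta+\beta\wedge\bar\alpha).
\]
Let $\beta$ be in its kernel and let $\omega$ be a K\"ahler form.
Multiplying by $\alpha\wedge\bar\beta\wedge\omega$ gives $\int_X\alpha\wedge\beta\wedge\bar\alpha\wedge\bar\beta\wedge\omega=0$, whence $\alpha\wedge\beta=0$.
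So $\beta=c\alpha$, and then $c+\bar c=0$.
The kernel thus has real dimension one, and $h^{1,1}(X)\geq2q-1$.
\end{proof}

\begin{proposition}\label{prop:ineq}
Every three-fold satisfies (\ref{eq:min}).
\end{proposition}

\begin{proof}
By Proposition \ref{prop:uniruled} we may assume that $X$ is not uniruled.
Put $s:=q-1$.
Proposition \ref{prop:chi} gives
\begin{equation}\label{eq:basic}
a=p+s+\chi(\OO_X)\leq p+s+u/11 ,
\end{equation}
which proves (\ref{eq:I}).
If $s\leq u/2$, then $a\leq p+u$ and we are done.
By Lemma \ref{lem:alb}, we may therefore assume that $q\geq2$ and that the Albanese image is a curve.
The Albanese map is then a fibration over a curve of genus $q$.
Its general fibre $F$ is not uniruled, so $\chi(\OO_F)\geq0$ and $e(F)\geq0$.

If $\chi(\OO_F)\geq1$, then $s+\chi(\OO_X)\leq u/11$ by Proposition \ref{prop:chi}, and again $a\leq p+u$.

Suppose that $\chi(\OO_F)=0$, and put $k:=h^{1,0}(F)=h^{2,0}(F)+1$.
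Formulas (\ref{eq:b2}) and (\ref{eq:h1}) show
\[
2a+u=b_2(X)-1\geq4ks .
\]
Inserting this into (\ref{eq:basic}), we get
\begin{equation}\label{eq:k}
\Bigl(1-\frac1{2k}\Bigr)a\leq p+\Bigl(\frac1{4k}+\frac1{11}\Bigr)u .
\end{equation}
If $k=1$, then $h^{2,0}(F)=0$ and hence $p=0$.
In this case (\ref{eq:k}) gives $a\leq u$.

If $k\geq2$, then (\ref{eq:k}) gives $\frac34a\leq p+\frac14u$, which implies (\ref{eq:II}).
Furthermore, $e(F)\geq0$ means $h^{1,1}(F)\geq2k$, so that $h^{1,1}(F)-h^{2,0}(F)\geq k+1\geq3$.
Lemma \ref{lem:higgs} now shows $h^{2,1}(X)\geq3s+1$, that is, $v\geq2s$.
Together with (\ref{eq:basic}), this proves (\ref{eq:III}).
\end{proof}

\section{Extremal examples}\label{sec:examples}

\subsection{A free quotient of a fibre square}\label{subsec:six}
In this subsection we prove part (\ref{item:six}) of Theorem \ref{thm:examples}.
Small resolutions of fibre products of elliptic surfaces were introduced by Schoen \cite{Schoen}, and free quotients of such fibre products were studied in the Calabi--Yau case by Bouchard--Donagi \cite{BD}.

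The modular curve $X(6)$ has genus one and twelve cusps.
The elliptic modular surface of level six \cite{Shioda} has a fibre of type $I_6$ over each cusp and no other singular fibres.
It carries a group $\Pi\cong(\Z/6)^2$ of pairwise disjoint torsion sections.
Let $\pi:S\to C$ be its pull-back under a connected \'etale cover $C\to X(6)$ of degree $d$.
Then $\pi$ has $12d$ singular fibres, and $R^1\pi_*\OO_S=L^{-1}$ with $\deg L=e(S)/12=6d$.

The group $\Pi$ acts on $S$ by translations.
On a singular fibre $S_t$, a section $P$ rotates the hexagon of components by $\ell_t(P)$, where $\ell_t:\Pi\to\Z/6$ is the homomorphism to the component group.
The kernel of $\ell_t$ embeds into $\C^*$.
It is therefore cyclic of order at most six, and so $\ell_t$ is surjective.

Choose a basis of $\Pi$ and define
\[
\varphi:=\begin{pmatrix}0&1\\1&1\end{pmatrix}\in\operatorname{End}(\Pi),\qquad G:=\{(P,\varphi P)\mid P\in\Pi\}\subset\Pi\times\Pi .
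\]
The group $G$ acts on $W:=S\times_CS$.
This is a projective variety whose only singularities are $36$ nodes in each singular fibre, located at the pairs of nodes of $S_t$.

\begin{lemma}\label{lem:free}
The group $G$ acts freely on $W$.
In each singular fibre, it permutes the $36$ components, as well as the $36$ nodes of $W$, simply transitively.
\end{lemma}

\begin{proof}
The characteristic polynomial $x^2-x-1$ of $\varphi$ is irreducible modulo $2$ and modulo $3$.
Hence $\ell_t$ and $\ell_t\circ\varphi$ are linearly independent modulo both primes, for every singular fibre $S_t$.
In other words, $\ell_t\times\ell_t:G\to(\Z/6)^2$ is bijective.

Stratify $S_t$ into six points and six copies of $\C^*$.
The product $S_t\times S_t$ then has four types of strata, with $36$ strata of each type, and $G$ permutes those of each type simply transitively.
On the smooth fibres, the nontrivial elements of $G$ act by nontrivial translations.
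\end{proof}

\begin{lemma}\label{lem:small}
There is a $G$-equivariant projective small resolution $\hat W\to W$.
\end{lemma}

\begin{proof}
For $P\in\Pi$, let $\mathcal I_P\subset\OO_W$ be the ideal of the graph of the translation by $P$.
These graphs are permuted by $G$, so $G$ acts on the blow-up $\hat W$ of the product ideal $\prod_P\mathcal I_P$.
Each $\mathcal I_P$ is invertible away from the nodes, and every node lies on some graph because $\ell_t$ is surjective.

Orient the hexagon $S_t$ and fix a local parameter $z$ on $C$ at $t$.
At each node of $S_t$, choose coordinates $x,y$ on $S$ with $xy=z$, such that the branch $x=0$ precedes the branch $y=0$.
At a node of $W$ we obtain an equation $xy=x'y'$.
Translations preserve the orientation, so any graph through this node has ideal $(x'-\epsilon x,\ y-\epsilon y')$ for a unit $\epsilon$.
On $W$ we have
\[
(x'-\epsilon x)\,y'=x\,(y-\epsilon y').
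\]
The blow-up of this ideal is thus the closure of the graph of the meromorphic function $x/y'$.
It is one of the two small resolutions of the node, and it does not depend on $\epsilon$.
Locally, it therefore equals the blow-up of the product ideal.
\end{proof}

By the two lemmas, $X:=\hat W/G$ is a smooth projective three-fold, and all fibres of $f:X\to C$ are irreducible.

Nodes are rational singularities, so by the K\"unneth formula the direct images of $\OO_{\hat W}$ on $C$ in degrees $0,1,2$ are $\OO_C$, $(L^{-1})^{\oplus2}$ and $L^{-2}$.
The group $G$ acts trivially on these vector bundles, because translations act trivially on the cohomology of a smooth fibre.
They are therefore also the direct images of $\OO_X$.
Since $C$ has genus one, (\ref{eq:Leray}) gives
\[
h^{1,0}(X)=1,\qquad h^{2,0}(X)=h^{3,0}(X)=12d .
\]

Similarly, with $\V:=R^1\pi_*\Q|_{C^\circ}$, we have $\V^1=\V^{\oplus2}$ and $\V^2=\Sym^2\V\oplus\Q^{3}$.
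The monodromy group of $\V$ has finite index in $\mathrm{SL}_2(\Z)$, so $\V$ and $\Sym^2\V$ have no invariants.
At each cusp, $c_t=2$.
By (\ref{eq:b2}) and (\ref{eq:h1}) we get $b_2(X)=1+24d+3$, and hence $h^{1,1}(X)=4$.

Finally, each singular fibre of $\hat W$ has Euler number $36+36$.
So $e(X)=24d$, and (\ref{eq:euler}) gives $h^{2,1}(X)=3$.
This proves part (\ref{item:six}) of Theorem \ref{thm:examples}.

\subsection{A Shimura curve of genus one}\label{subsec:shimura}
We refer to \cite{Voight} for the arithmetic of quaternion algebras.
Let $O$ be a maximal order in the indefinite quaternion algebra over $\Q$ of discriminant $65$, and let $O^1$ be its group of elements of reduced norm one.
The different of $O$ is the two-sided ideal $J=\{x\in O\mid\nrd(x)\in65\Z\}$.
It satisfies $J^2=65\,O$ and $O/J\cong\mathbb F_{25}\times\mathbb F_{169}$.

The following facts come from the standard formulas for the genus of a Shimura curve and for the fixed points of Atkin--Lehner involutions \cite{Ogg}.
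Since $13\equiv1\pmod{12}$, the group $O^1/\pm1$ acts freely on the upper half-plane.
The quotient $\tilde C$ is a compact curve of genus $1+(5-1)(13-1)/12=5$.
The elements of $O$ of reduced norm $65$ induce the Atkin--Lehner involution $w_{65}$ of $\tilde C$.
Its number of fixed points is the class number of $\Z[\sqrt{-65}]$, which is $8$.
By Riemann--Hurwitz, $C:=\tilde C/w_{65}$ has genus one.

Consider the even lattice
\[
T:=\{x\in J\mid\trd(x)=0\},\qquad (x,x):=-2\nrd(x)/65 ,
\]
of signature $(2,1)$.
Let $\Gamma$ be the group of isometries of $T$ which consists of the maps $x\mapsto\gamma x\gamma^{-1}$ with $\gamma\in O^1$, and the maps $x\mapsto-wxw^{-1}$ with $w\in O$ and $\nrd(w)=65$.
Let $\D$ be a component of
\[
\{\tau\in\CP(T_\C)\mid(\tau,\tau)=0,\ (\tau,\bar\tau)>0\}.
\]
It is equivariantly isomorphic to the upper half-plane, and $\Gamma\backslash\D=C$.
By a root we mean a lattice vector $\delta$ of square $-2$, and $s_\delta$ denotes the corresponding reflection.

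\begin{lemma}\label{lem:lattice}
The group $\Gamma$ contains $s_\delta$ for every root $\delta\in T$, and every nontrivial stabilizer of a point of $\D$ has the form $\{1,s_\delta\}$.
Moreover, $\Gamma$ acts trivially on $T^\vee/T$.
\end{lemma}

\begin{proof}
The roots are the elements $\delta\in O$ of trace zero and norm $65$, and $s_\delta(x)=-\delta x\delta^{-1}$.
Stabilizers have order at most two, since $O^1/\pm1$ acts freely.
If an element $w$ of norm $65$ has a fixed point, then so has $w^2/65\in O^1$, and hence $w^2\in\Q$.
As $w\notin\Q$, its trace vanishes and $w$ is a root.

In particular, roots exist, and $\Gamma$ is generated by the image of $O^1$ and one reflection $s_\delta$.
The reflection acts trivially on $T^\vee/T$ because $s_\delta(x)=x+(x,\delta)\delta$.
The dual of $J$ for the form $\trd(x\bar y)/65$ is $O$, so $T^\vee$ consists of the elements $x_0:=x-\trd(x)/2$ with $x\in O$.
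For $\gamma\in O^1$, the element $\gamma x_0\gamma^{-1}-x_0=\gamma x\gamma^{-1}-x$ has trace zero.
It lies in $J$ because $O/J$ is commutative, and so it lies in $T$.
\end{proof}

\subsection{A family of nodal K3 surfaces}\label{subsec:K3}
We now prove part (\ref{item:K3}) of Theorem \ref{thm:examples}.
Families of K3 surfaces of Picard rank $19$ over curves have been studied for instance in \cite{STZ,DHNT}.
We use the Torelli theorem and the surjectivity of the period map as in \cite[Chapters 6 and 7]{Huy}.

An even lattice of rank three embeds primitively into a sum of three hyperbolic planes, so we can embed $T$ primitively into the K3 lattice $\Lambda$.
The complement $M:=T^\perp$ has signature $(1,18)$.
By Lemma \ref{lem:lattice}, the action of $\Gamma$ extends to $\Lambda$ by the identity on $M$.

The hyperplanes $m^\perp$, where $m\in M^\vee$ and $-2\leq(m,m)<0$, are locally finite in the positive cone of $M_\R$.
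Choose a primitive vector $h\in M$ of positive square which lies on none of them.
Then any root $\delta\in\Lambda$ which is orthogonal to $h$ and to some $\tau\in\D$ belongs to $T$.
To see this, write $\delta=m+x$ with $m\in M^\vee$ and $x\in T^\vee$.
As $x\perp\tau$, we have $(x,x)\leq0$ and so $(m,m)\geq-2$.
As $m\perp h$, either $m=0$ or $(m,m)<0$, and the latter is excluded by the choice of $h$.

\begin{proposition}\label{prop:K3}
There is a smooth projective three-fold $X$ with a fibration $f:X\to C$ whose fibres are K3 surfaces, except for eight irreducible fibres with one node each.
The monodromy group on $H^2$ of a smooth fibre is $\Gamma$, and $\deg f_*\omega_{X/C}=4$.
\end{proposition}

\begin{proof}
Let $\D^\circ\subset\D$ be the set of points with trivial stabilizer.
For $\tau\in\D^\circ$, no root of $\Lambda$ is orthogonal to both $\tau$ and $h$.
Hence $\D^\circ$ carries a family of marked K3 surfaces with the given periods, on which $h$ is ample.
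By the Torelli theorem, the action of $\Gamma$ lifts uniquely to this family, compatibly with the markings.
The quotient is a smooth family over the complement of eight points in $C$.

Let $\tau_0\in\D$ have stabilizer $\{1,s_\delta\}$.
There is a marked K3 surface $Y$ with period $\tau_0$ on which $h$ is nef.
The only roots orthogonal to $\tau_0$ and $h$ are $\pm\delta$.
So $h$ defines a contraction $Y\to Z$ of a single $(-2)$-curve to a node, and $h$ is ample on $Z$.

Since $H^2(Y,T_Y)=0$, the results of Burns--Wahl \cite{BW} apply.
The Kuranishi space $\Def(Z)$ is smooth and maps submersively onto the base of the versal deformation $xy+z^2=t$ of the node, and $\Def(Y)\to\Def(Z)$ is the double cover given by $\sqrt t$.
We identify $\Def(Y)$ with a neighbourhood of $\tau_0$ in the period domain of $\Lambda$.
The two points over a general point of $\Def(Z)$ correspond to the same surface, with markings that differ by the Picard--Lefschetz reflection.
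So the covering involution is $s_\delta$.

The curve $\D$ is stable under $s_\delta$, which acts nontrivially on it.
Hence $\D$ is transversal to the fixed divisor $\{\sqrt t=0\}$.
Its image in $\Def(Z)$ is therefore a smooth germ, identified with the germ of $C$ at the image of $\tau_0$, on which $t$ is a coordinate.
The restriction of the Kuranishi family of $Z$ to this germ has smooth total space.
The polarization of $Z$ extends to it, since $h$ remains of type $(1,1)$, and it is ample on nearby fibres.
By the Torelli theorem, this local family agrees over the punctured germ with the one constructed above.

Gluing, we obtain a compact complex manifold $X$ with a map $f:X\to C$.
The local polarizations differ by line bundles from the base, and they glue since $H^2(C,\OO_C^*)=0$.
So $f$ admits a relatively ample line bundle, and $X$ is projective.

The sheaf $\lambda:=f_*\omega_{X/C}$ is a line bundle whose formation commutes with base change.
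Over $\D$, the family locally admits a crepant simultaneous resolution.
Thus the pull-back of $\lambda$ to $\D$ is the tautological bundle $\OO(-1)$, equivariantly for $\Gamma$.
On a conic, $\OO(-1)$ is isomorphic to the canonical bundle, equivariantly for the special orthogonal group.
So the pull-back of $\lambda$ to $\tilde C$ has degree $2\cdot5-2=8$, and $\deg\lambda=4$.
\end{proof}

Let $X_d$ be the pull-back of $X$ under a connected \'etale cover of $C$ of degree $d$.
We have $R^1f_*\OO_X=0$ and $R^2f_*\OO_X=\lambda^{-1}$, so (\ref{eq:Leray}) gives
\[
h^{1,0}(X_d)=1,\qquad h^{2,0}(X_d)=0,\qquad h^{3,0}(X_d)=4d .
\]
A subgroup of finite index in $\Gamma$ has no invariants in $T_\Q$, so its invariants in $\Lambda_\Q$ are $M_\Q$.
Hence (\ref{eq:b2}) gives $h^{1,1}(X_d)=b_2(X_d)=20$.
There are $8d$ nodal fibres over a base of genus one, so $e(X_d)=-8d$.
By (\ref{eq:euler}), $h^{2,1}(X_d)=19$.
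This completes the proof of Theorem \ref{thm:examples}.

\subsection{Kuga three-folds}\label{subsec:kuga}
Let $C_g$ be the quotient of the upper half-plane by a torsion free subgroup of finite index in $O^1$.
Its genus $g$ can be made arbitrarily large.
Let $f:X\to C_g$ be the universal family of abelian surfaces with multiplication by $O$.
It is a smooth morphism from a projective three-fold \cite{KS}.
Its Hodge bundle is $L^{\oplus2}$, where $L$ is the bundle of modular forms of weight one, of degree $g-1$.
Moreover, $\V^1\otimes\R=\V^{\oplus2}$, where $\V$ is given by the standard representation of $\mathrm{SL}_2(\R)$.

As in Section \ref{subsec:six}, formula (\ref{eq:Leray}) gives $h^{1,0}=g$, $h^{2,0}=4g-4$ and $h^{3,0}=3g-3$.
Formulas (\ref{eq:b2}) and (\ref{eq:h1}) give $b_2=1+(8g-8)+3$, so $h^{1,1}=4$.
Since $e(X)=0$, we get $h^{2,1}=3g$ from (\ref{eq:euler}).
Thus
\begin{equation}\label{eq:kuga}
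l(X)=(g,\ 4g-4,\ 3g-3,\ 3,\ 2g).
\end{equation}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}
Let $\mathcal H\subset\R^5$ be the closed convex hull of the vectors $l(X)$.
Let $\mathcal C$ be the cone of nonnegative vectors which satisfy (\ref{eq:min}).
Proposition \ref{prop:ineq} shows $\mathcal H\subseteq\mathcal C$.

We first check that the seven vectors in the theorem generate $\mathcal C$.
Let $x=(q,a,p,u,v)\in\mathcal C$, and suppose that $t:=a-u-p$ is positive.
By (\ref{eq:min}), $t\leq\min(q,p/3,v/2)$.
Hence
\[
x-t\cdot(1,4,3,0,2)=(q-t,\ u+p-3t,\ p-3t,\ u,\ v-2t)
\]
is nonnegative, and its second entry is the sum of the third and the fourth.
We are thus reduced to vectors with $a\leq u+p$.
For these, write $a=a_1+a_2$ with $0\leq a_1\leq u$ and $0\leq a_2\leq p$.
Then
\[
x=a_1(e_a+e_u)+a_2(e_a+e_p)+q\,e_q+(p-a_2)e_p+(u-a_1)e_u+v\,e_v .
\]

The set $\mathcal H$ is closed and convex, and it contains $l(\CP^3)=0$.
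It therefore contains the ray spanned by a vector $x$ as soon as there are three-folds $X_m$ and numbers $t_m\to\infty$ with $l(X_m)/t_m\to x$.
We have such a sequence for each of the seven vectors.
\begin{itemize}
\item $e_q$: the product of $\CP^2$ with a curve of genus $g$ has $l=(g,0,0,1,0)$.
\item $e_u$: the blow-up of $\CP^3$ in $m$ points has $l=(0,0,0,m,0)$.
\item $e_v$: the blow-up of $\CP^3$ in a curve of genus $g$ has $l=(0,0,0,1,g)$.
\item $e_a+e_u$: by Roulleau--Urz\'ua \cite{RU}, there are simply connected minimal surfaces of general type $S_m$ whose ratios $c_1^2/c_2$ are pairwise distinct and tend to $3$.
Then $h^{2,0}(S_m)\to\infty$, and $h^{1,1}(S_m)/h^{2,0}(S_m)\to1$ by Noether's formula.
We use $l(S_m\times\CP^1)=(0,h^{2,0}(S_m),0,h^{1,1}(S_m),0)$.
\item $e_a+e_p$ and $e_p$: these come from the two families in Theorem \ref{thm:examples}.
\item $(1,4,3,0,2)$: this comes from (\ref{eq:kuga}).
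\end{itemize}
Hence $\mathcal H=\mathcal C$.
An affine linear inequality which holds for all three-folds thus holds on $\mathcal C$.
By Farkas' lemma, it is a nonnegative combination of (\ref{eq:Lef}), (\ref{eq:I})--(\ref{eq:III}) and $0\leq1$.

Each of the seven vectors turns four linearly independent defining inequalities of $\mathcal C$ into equalities, so it spans an extremal ray.
This proves Theorem \ref{thm:main}. \qed

\begin{remark}
The vectors $(0,4,3,0,2)$, $(1,1,0,0,2)$ and $(1,4,3,0,0)$ violate only (\ref{eq:I}), only (\ref{eq:II}) and only (\ref{eq:III}) respectively.
So all three inequalities are needed.
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor:dom}]
The two bounds follow from (\ref{eq:Lef}) and (\ref{eq:II}).
The rays $e_p$, $e_u$ and $e_v$ exclude any bound for $h^{3,0}$, $h^{1,1}$ and $h^{2,1}$.
The ray $e_q$ shows that a bound for $h^{1,0}$ involves $h^{2,1}$.
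The rays $e_a+e_u$ and $e_a+e_p$ show that a bound for $h^{2,0}$ involves both $h^{1,1}$ and $h^{3,0}$.
\end{proof}

\section{Proof of Theorem \ref{thm:trunc}}\label{sec:trunc}
For a finite group $G$ acting on a smooth projective variety $T$, we write
\[
H(T,G):=\sum_{i,j}\dim H^{i,j}(T)^G\,x^iy^j .
\]
In \cite{Sch}, each outer Hodge number comes from a group action on a product of hyperelliptic curves.
Products of these actions create unwanted classes, namely the cup products of the prescribed ones.
We avoid these by letting forms of different degrees share curve factors, in such a way that the character of any cup product does not occur in cohomology.

\subsection{An action with prescribed outer Hodge numbers}

\begin{proposition}\label{prop:outer}
For any natural numbers $g_2,\dots,g_{n-1}\geq0$, there is a finite group $G_0$ acting on a product of curves $T_0$ with
\[
H(T_0,G_0)=(1+xy)^{2n-4}+\sum_{k=2}^{n-1}g_k\,(x^k+y^k).
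\]
\end{proposition}

\begin{proof}
Put $N_k:=2g_k+1$, and let $N\geq3$ be an odd common multiple of the $N_k$.
The group $A:=\mu_{2N}\times\mu_2$ acts on the hyperelliptic curve $D$ given by $w^2=z^{2N}+1$, by scaling $z$ and $w$.
We write its characters as pairs $(\theta,\epsilon)\in(\frac1{2N}\Z/\Z)\times\Z/2$.
The forms $z^{i-1}dz/w$ with $1\leq i\leq N-1$ are a basis of $H^{1,0}(D)$.
Hence the eigenspace of $(\theta,\epsilon)$ in $H^*(D,\C)$ is
\begin{itemize}
\item $H^0\oplus H^2$, if $(\theta,\epsilon)=(0,0)$;
\item a line of type $(1,0)$, if $\epsilon=1$ and $0<\theta<1/2$;
\item a line of type $(0,1)$, if $\epsilon=1$ and $1/2<\theta<1$;
\item zero in all other cases.
\end{itemize}

Let $T_0:=\prod_{k=2}^{n-1}(D_k\times D'_k)$, where all factors are copies of $D$.
Let $\Lambda_k:=(\frac1{N_k}\Z/\Z)\times\Z/2$.
To $(\theta,\epsilon)\in\Lambda_k$ we attach the character of $A^{2n-4}$ which is
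\[
(\theta,\epsilon)\ \text{ on } D'_k \text{ and on } D_2,\dots,D_{k-1},\qquad
(\epsilon/2-\theta,\ \epsilon)\ \text{ on } D_k,
\]
and trivial on the remaining factors.
This defines a homomorphism from $\bigoplus_k\Lambda_k$ to the character group of $A^{2n-4}$.
It is injective, as one sees on the factors $D'_k$.
Let $G_0\subset A^{2n-4}$ be the common kernel of these characters.
Then $H^*(T_0,\C)^{G_0}$ is the sum of the eigenspaces of all elements $(\theta_k,\epsilon_k)_k$ of $\bigoplus_k\Lambda_k$.

Consider such an element with nonzero eigenspace, and call $k$ active if $(\theta_k,\epsilon_k)\neq(0,0)$.
By the K\"unneth formula, the factor $D'_k$ forces $\epsilon_k=1$ and $\theta_k\neq0$ for every active $k$.
Suppose that there are at least two active indices, and let $k<m$ be the two largest.
The character on $D_k$ is then $(1/2-\theta_k+\theta_m,\ 0)$.
It is nontrivial, because $\theta_k$ and $\theta_m$ have odd order.
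So it does not occur in $H^*(D,\C)$, a contradiction.

If $k$ is the only active index, then exactly $k$ factors carry a nontrivial character.
The eigenspace is a line of type $(k,0)$ for the $g_k$ values $0<\theta_k<1/2$, and a line of type $(0,k)$ for the other $g_k$ values.
Finally, the trivial character contributes $(1+xy)^{2n-4}$.
\end{proof}

\subsection{Passing to a smooth variety}
The next lemma is Schreieder's construction \cite[Proposition 12]{Sch}.
There, $G_0$ is required to have a fixed point on $T_0$.
We use an orbit instead and repeat the short argument.

\begin{lemma}\label{lem:key}
Let finite groups $G_0,\dots,G_r$ act on smooth projective varieties $T_0,\dots,T_r$.
Then there is an $n$-dimensional smooth projective variety $X$ such that, for $i+j<n$, the number $l^{i,j}(X)$ is the coefficient of $x^iy^j$ in
\[
\Phi:=H(T_0,G_0)+xy\sum_{k=1}^rH(T_k,G_k).
\]
\end{lemma}

\begin{proof}
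For $k\geq1$, choose a representation $V_k$ of $G_k$ and an equivariant embedding $T_k\subset\CP(V_k)$.
Put $G:=\prod_{k\geq0}G_k$ and $V:=\C[G]^{\oplus(n+1)}\oplus\bigoplus_{k\geq1}V_k$.
Fix a $G_0$-orbit $B\subset T_0$.
Let $\tilde Y$ be the blow-up of $T_0\times\CP(V)$ along the disjoint $G$-stable submanifolds $B\times T_k$ with $k\geq1$.

For $\gamma\in G\setminus\{1\}$, each eigenspace of $\gamma$ in $\C[G]^{\oplus(n+1)}$ has codimension greater than $n$.
This representation is a summand of $V$.
Up to a twist by a character of $\langle\gamma\rangle$, it is also a summand of the normal space at each $\gamma$-fixed point of a centre.
Hence $G$ acts freely on $\tilde Y$ outside a subset of codimension greater than $n$.
The Godeaux--Serre construction \cite[Lemma 6]{Sch} then gives a smooth $n$-dimensional subvariety $X\subset\tilde Y/G$ with $H^m(X)\cong H^m(\tilde Y)^G$ as Hodge structures for $m<n$.

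We have $H^*(B\times T_k)^G=H^*(T_k)^{G_k}$, and all centres have codimension greater than $n$.
By the K\"unneth and blow-up formulas, $H(\tilde Y,G)$ agrees with $\Phi/(1-xy)$ in degrees less than $n$.
This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:trunc}]
Take $(T_0,G_0)$ from Proposition \ref{prop:outer} with $g_k=h^{k,0}$.
For the inner Hodge numbers we use \cite[Lemmas 8 and 9]{Sch}.
For $r\geq s\geq1$ with $r+s>2$, and any $g\geq0$, these lemmas provide a finite group $G_{r,s}$ acting on a product of curves $T_{r,s}$ with
\[
xy\,H(T_{r,s},G_{r,s})=\sum_{i\geq1}c^{\,i}_{r,s}(xy)^i+
\begin{cases}
g\,(x^ry^s+x^sy^r)&\text{if } r>s,\\
g\,(xy)^r&\text{if } r=s,
\end{cases}
\]
where $0\leq c^{\,i}_{r,s}\leq i$ does not depend on $g$.

We use one such action for each pair with $2<r+s<n$.
There are at most $(n-1)^2/4$ pairs, so our assumption gives
\[
c_i:=\binom{2n-4}{i}+\sum_{r,s}c^{\,i}_{r,s}\ \leq\ l^{i,i}\qquad\text{for }1\leq i<n/2 .
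\]
Choose $g=l^{r,s}$ if $r>s$, and $g=l^{r,r}-c_r$ if $r=s$.
Lemma \ref{lem:key} yields a variety $X$ with the prescribed primitive Hodge numbers in degrees less than $n$, except that $l^{1,1}(X)=c_1$.
Blowing up $l^{1,1}-c_1$ points corrects this entry and changes no other primitive Hodge number.
\end{proof}

\begin{remark}\label{rem:q}
No smooth projective variety $X$ has $h^{1,0}\geq3$, $h^{2,0}=1$ and $h^{3,0}=0$.
If the Albanese image had dimension at least two, then multiplication by the form $\alpha$ from the proof of Lemma \ref{lem:alb} would give $h^{2,0}\geq h^{1,0}-1\geq2$.
So there is a fibration $f$ over a curve of genus $h^{1,0}$.
As $h^{3,0}=0$, the two-form vanishes on a general fibre and thus induces a nonzero one-form on it.
Then $R^1f_*\OO_X$ has positive rank, and it is dual to a nef bundle by \cite{Kol}.
Riemann--Roch and the Leray spectral sequence give $h^{2,0}\geq h^{1,0}-1\geq2$ once more.
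\end{remark}

\end{document}
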